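\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\err}{\mathrm{err}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{Nonexistence of radial bubble towers for the energy critical\\ Schr\"odinger equation in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The focusing, energy-critical Schr\"odinger equation is known to have radial two-bubble solutions in every dimension $d\ge6$. We prove that in dimensions $3$ and $4$ no radial solution decomposes into two or more ground states and a free wave, either at a finite blow-up time or at infinite time. The phases, the scales and the radiation are arbitrary. In dimension $3$ we prove more: if a bounded radial solution converges to a ground state at its smallest scale, then the rest of the solution, whatever its size, has finite scattering norm.
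\end{abstract}

\section{Introduction}

\subsection{Background}

Let $d\ge3$ and $n=d-2$. We study radial solutions of
\[
 i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{4/n}u,\qquad u(0)\in\dot H^1(\R^d). \tag{NLS}
\]
The equation and its conserved energy are invariant under phase rotation and under the scaling $u\mapsto\lambda^{-n/2}u(t/\lambda^2,x/\lambda)$. By a solution we mean a strong solution: it is continuous in $\dot H^1$ and has finite Strichartz norms on compact time intervals. Each datum has a unique solution on a maximal interval $[0,T_+)$, see \cite{CW,KM}. The ground states, or bubbles, are the stationary solutions $e^{i\theta}W_\lambda$, where
\[
 W(x)=(dn)^{n/4}(1+|x|^2)^{-n/2},\qquad W_\lambda(x)=\lambda^{-n/2}W(x/\lambda).
\]
The radial dynamics below, at and slightly above the energy of $W$ were studied by Kenig--Merle \cite{KM}, Duyckaerts--Merle \cite{DM} and Nakanishi--Roy \cite{NR}, respectively.

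\paragraph{Soliton resolution} A radial solution which is bounded in $\dot H^1$ is conjectured to satisfy
\begin{equation}\label{res}
 u(t)=\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}+e^{it\Delta}u_++o_{\dot H^1}(1),\qquad t\to T_+,
\end{equation}
where $u_+\in\dot H^1$ is radial and
\begin{equation}\label{scales}
 \lambda_{j+1}(t)/\lambda_j(t)\to0\quad(1\le j<J),\qquad\qquad \lambda_1(t)\to0\ \text{ if }T_+<\infty .
\end{equation}
We call a solution with these properties a \emph{$J$-bubble solution}. The corresponding decomposition is a theorem for the radial 3D wave equation \cite{DKM}. For (NLS) it is open.

\subsection{Main topic and result}

Our question is which values of $J$ occur in \eqref{res}. We first recall what is known.

\paragraph{One bubble} In dimension $3$, Ortoleva--Perelman \cite{OP} constructed global one-bubble solutions whose scale tends to zero or to infinity. Schmid \cite{Sc} and T.~Kim \cite{Kblow} constructed one-bubble solutions which blow up in finite time.

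\paragraph{Several bubbles} Two-bubble solutions were constructed by Jendrej \cite{J} for $d\ge7$, and recently by Jendrej--Li--Xu \cite{JLX} for $d=6$. To our knowledge the question has remained open in all lower dimensions, even for $J=2$ and $u_+=0$.

\paragraph{Other equations} Shen \cite{Shen} proved that a radial solution of the 3D energy-critical wave equation has at most one bubble. His proof uses finite speed of propagation and channels of energy. T.~Kim \cite{Kheat} proved the same for the radial critical heat equation with $d=3,4,5$, by a parabolic energy method. Equation (NLS) has neither finite speed of propagation nor dissipation, and each of its bubbles carries a phase which is free to rotate.

\paragraph{Main result} We answer the question for the quintic equation in $\R^3$ and the cubic equation in $\R^4$.

\begin{theorem}\label{main}
Let $d\in\{3,4\}$ and $0<T_+\le\infty$. If a radial solution of (NLS) satisfies \eqref{res} and \eqref{scales}, then $J\le1$.
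\end{theorem}

In dimension $3$ we do not need the full decomposition \eqref{res}. A ground state at the smallest scale excludes every other coherent structure, stationary or not.

\begin{theorem}\label{main3}
Let $d=3$ and let $u$ be a radial solution, bounded in $\dot H^1$ on $[0,T_+)$. Assume that there are functions $\lambda_*>0$ and $\theta_*$, with $\lambda_*(t)\to0$ if $T_+<\infty$, such that
\begin{equation}\label{core}
 e^{-i\theta_*(t)}\lambda_*(t)^{n/2}u(t,\lambda_*(t)\,\cdot)\longrightarrow W\quad\text{in }L^{2d/n}_{\rm loc}(\R^d),\qquad t\to T_+ .
\end{equation}
Then there are $C^1$ functions $\lambda,\theta$ on some interval $[t_0,T_+)$, with $\lambda/\lambda_*\to1$ and $e^{i(\theta-\theta_*)}\to1$, such that
\[
 g=u-e^{i\theta}W_\lambda\in L^{10}([t_0,T_+)\times\R^3).
\]
Moreover, $g(t)$ converges in $L^6(\R^3)$ as $t\to T_+$, and the limit is zero if $T_+=\infty$.
\end{theorem}

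\begin{remark}
Neither theorem restricts the size of the energy or assumes regularity or decay beyond $\dot H^1$. Theorem \ref{main} is false for $d\ge6$ by \cite{J,JLX}. Thus $d=5$ is the only dimension in which the existence of radial multi-bubble solutions remains undecided.
\end{remark}

\begin{remark}
We do not prove the soliton resolution conjecture. In Theorem \ref{main3} the convergence \eqref{core} is a hypothesis, and we do not claim that $g$ approaches a free wave in $\dot H^1$.
\end{remark}

\subsection{General idea}

\paragraph{A bubble in a constant field} Our starting point is the idea of \cite{Shen}. Seen from the smallest bubble, the next one is a nonzero constant. The linearized elliptic equation has no regular solution which tends to this constant at infinity. Hence the two bubbles cannot coexist without radiation, and Shen uses the Hardy--Littlewood maximal function to show that there is not enough of it. Our version of his elliptic obstruction is Lemma \ref{liouville}(a).

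\paragraph{Screening} We turn the obstruction into a space-time estimate. Rescale the solution so that the second smallest bubble has size one. Let $N(t)$ be the amplitude of the remainder in the core of the smallest bubble. We prove that $N$ is small in $L^2_t$, although the surrounding field is of order one. On the other hand, testing the equation against the fundamental solution of $\Delta$ shows that $N$ controls the time averages of the surrounding field at the origin. This contradicts $W(0)\ne0$. In dimension $3$ the argument applies to an arbitrary surrounding field, and unique continuation then shows that the field vanishes identically.

\paragraph{Major tools} During the relevant time interval the small scale may change by an unbounded factor, and the phase may wind many times. So the parameters can be frozen only on short intervals, and the waves emitted earlier must be controlled separately. In dimension $3$ we represent these waves by the Dirichlet propagator on the half-line, which bounds their effect by a small multiple of a maximal function. In dimension $4$ a non-integrable memory term remains. We control it by a positive definite kernel adapted to the moving scale.

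Several ingredients are borrowed. Wiener's lemma is used for dispersive equations in \cite{BG}, positive kernels are classical in the theory of Volterra equations \cite{GLS}, and the choice of times in Section 6.2 is a doubling argument as in \cite{PQS}. The absence of nonzero embedded eigenvalues for the linearization at $W$ is due to T.~Kim \cite{Kspec}. We include a short proof of the radial case to keep the paper self-contained.

\subsection{Structure of this work}

Section 2 collects linear estimates and a unique continuation lemma. Section 3 separates the smallest bubble from the solution, and Section 4 treats the linearized equation. The screening estimates are proved in Section 5 and the theorems in Section 6.

\section{Preliminary results}

\paragraph{Notation} From now on $n=d-2\in\{1,2\}$ and all functions are radial. Unless a domain is indicated, a spatial $L^q$ norm is taken on $(0,\infty)$ with the measure $dm=r^{n-1}dr$. We write $L^aL^b$ for $L^a_tL^b_r$, $\Delta_n$ for the radial Laplacian of $\R^n$, and $\cM$ for the maximal function in $t$. Also $\jp y=(1+y^2)^{1/2}$ and $\hat\cK(\omega)=\int e^{i\omega\sigma}\cK(\sigma)d\sigma$. Implicit constants are absolute unless a subscript is shown.

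\subsection{Lowering the dimension}

Put $Dg=rg_r+ng$, so that $D^{-1}\eta=r^{-n}\int_0^r\eta\,dm$. By Hardy's inequality $D^{-1}$ is bounded on $L^q$ for $1<q\le\infty$. If we drop the area of the sphere from the $\dot H^1$ norm, then
\[
 \|Dg\|_{L^2}=\|g\|_{\dot H^1},\qquad r^{n/2}|g(r)|\le\|g\|_{\dot H^1},\qquad \Delta_dg=r^{-1}(Dg)_r,\qquad D\Delta_d=\Delta_nD .
\]
We also use the standard radial inequalities
\begin{equation}\label{radial}
 r^{n}|g(r)|^2\lesssim\|g\|_{L^{2d/n}(r<|x|<2r)}\|g\|_{\dot H^1},\qquad
 \|g\|_{L^6(\R^3)}^6\lesssim\|r^{1/2}g\|_{L^\infty}^4\|g\|^2_{\dot H^1}.
\end{equation}
Let $S(t)=e^{it\Delta_n}$ and $\cI F=i\int_{t_0}^tS(t-t')F(t')dt'$, where $t_0$ is the initial time. With $E_\tau(x)=(4\pi i\tau)^{-1/2}e^{ix^2/4\tau}$, the kernel of $S(\tau)$ with respect to $dm$ is
\[
 K(\tau,r,\rho)=\begin{cases}E_\tau(r-\rho)+E_\tau(r+\rho),&n=1,\\
 (2i\tau)^{-1}e^{i(r^2+\rho^2)/4\tau}J_0(r\rho/2\tau),&n=2.\end{cases}
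\]
We need the following Strichartz estimates:
\begin{align}
 n=1:\quad&\|S(t)\eta_0+\cI(F+R)\|_{L^4L^\infty}\lesssim\|\eta_0\|_{L^2}+\|F\|_{L^1L^2}+\|R\|_{L^{4/3}L^1};\label{str1}\\
 n=2:\quad&\|S(t)\eta_0+\cI R\|_{L^2L^\infty\cap L^4L^4}\lesssim\|\eta_0\|_{L^2}+\|R\|_{L^{4/3}L^{4/3}},\qquad\|\cI F\|_{L^4L^4}\lesssim\|F\|_{L^2L^1}.\label{str2}
\end{align}
The homogeneous $L^2L^\infty$ bound is Tao's radial endpoint estimate \cite{Tao}. The inhomogeneous bounds follow by duality and the Christ--Kiselev lemma \cite{CK}.

For a solution on a compact interval, $\nabla f(u)$ lies in the dual Strichartz space $L^{2(d+2)/(d+4)}_{t,x}$, whose exponent is less than $2$. The same lemma therefore gives $Du\in L^{4/n}L^\infty$, and hence $f(u)\in L^1\dot H^1$. By density, $Du(t)$ is continuous on $[0,\infty)$ for almost every $t$.

\subsection{Two linear lemmas}

\begin{lemma}\label{compact}
Let $n=1$. If $\eta_k$ is bounded in $L^2$ and $R_k$ is bounded in $L^{4/3}L^1$, then $h_k=S(t)\eta_k+\cI R_k$ is precompact in $L^2([0,T];C[0,1])$.
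\end{lemma}
\begin{proof}
Consider $\mathcal T=S(\cdot):L^2\to L^2([0,T];C[0,1])$. The kernel of $\mathcal T\mathcal T^*$ is $O(|t-t'|^{-1/2})$ and is smooth for $t\ne t'$. So $\mathcal T\mathcal T^*$ is compact, and so is $\mathcal T$. Thus $\|\mathcal TP_{>\nu}\|\to0$ as $\nu\to\infty$, where $P_{>\nu}$ is a smooth frequency cut-off. By the Christ--Kiselev lemma, $P_{>\nu}h_k\to0$ uniformly in $k$. For fixed $\nu$ the functions $P_{\le\nu}h_k$ are bounded and equicontinuous.
\end{proof}

\begin{lemma}[Wiener's lemma, Bochner--Phillips \cite{BP}]\label{wiener}
Let $X$ be a complex Banach space and let $\cK\in L^1(\R;\mathcal L(X))$. If $1-\hat\cK(\omega)$ is invertible for every $\omega\in\R$, then its inverse equals $1+\hat{\mathcal R}(\omega)$ for some $\mathcal R\in L^1(\R;\mathcal L(X))$. In particular, $\xi\mapsto\xi-\cK*\xi$ is invertible on every $L^q(\R;X)$.
\end{lemma}

\subsection{Unique continuation}

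The next lemma is in the spirit of the uniqueness theorems for solutions supported in a half-space, see \cite{IK}. We prove it directly at the regularity we need.

\begin{lemma}\label{uc}
Let $d=3$ and let $u$ be a solution on $[0,T]$ with $Du(t,0)=0$ for almost every $t$. Then $u=0$.
\end{lemma}
\begin{proof}
Let $v=ru$ and $V=|u|^4$ for $r>0$, and extend both by zero. Since $v$ and $v_r=Du$ vanish at $r=0$, we have $iv_t+v_{rr}+Vv=0$ on the whole line, with $Vv\in L^1\dot H^1(\R)$. For $\alpha>2$ put $a=(r+\rho)^{-\alpha}$ and $H_{\alpha,\rho}(t)=\int_0^\infty a|v|^2dr$. For $\rho>0$ the virial identity, justified by mollifying in $r$, reads
\[
 H_{\alpha,\rho}''=\int_0^\infty\Big(4a''|v_r|^2-a''''|v|^2-\tfrac43\big(a''+\tfrac2ra'\big)V|v|^2\Big)dr .
\]
Hardy's inequality gives $4\int(r+\rho)^{-\alpha-2}|v_r|^2\ge(\alpha+3)^2H_{\alpha+4,\rho}$. Also $a''+2a'/r\le a''$, and the left side is positive only if $2(r+\rho)<(\alpha+1)r$. Hence
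\[
 H''_{\alpha,\rho}\ge\alpha(\alpha+1)\int_0^\infty\Big[\alpha+3-\tfrac43(r+\rho)^2V\,\one_{2(r+\rho)<(\alpha+1)r}\Big]\frac{|v|^2\,dr}{(r+\rho)^{\alpha+4}} .
\]
Let $M=\sup_t\|u(t)\|_{\dot H^1}$. Then $r^2V\le M^4$, and $r^2V\to0$ as $r\to0$ uniformly in $t$. Choose $r_\alpha$ with $(\alpha+1)^2r^2V\le1$ for $r\le r_\alpha$, and let $\rho\le r_\alpha$. The subtracted term in the bracket is at most $1/3$ for $r\le r_\alpha$ and at most $6M^4$ for $r>r_\alpha$. Therefore
\[
 H''_{\alpha,\rho}\ge\tfrac12\alpha^3H_{\alpha+4,\rho}-C_\alpha,
\]
where $C_\alpha$ is independent of $\rho$ and is zero if $\alpha\ge12M^4$.

We have $H_{5/2,0}\in L^1$ because $u\in L^4L^\infty$. Testing against cut-off functions in time and letting $\rho\to0$, we find by induction that $H_{\alpha,0}\in L^1_{\rm loc}(0,T)$ for all $\alpha\in\frac52+4\mathbb N$. Fix such an $\alpha\ge12M^4$ and intervals $I'\Subset I''\Subset(0,T)$. Using $j$ nested cut-offs with second derivatives $O(j^2)$, we obtain
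\[
 r_0^{-\alpha-4j}\int_{I'}\int_0^{r_0}|v|^2\,dr\,dt\le\int_{I'}H_{\alpha+4j,0}\,dt\le\frac{(Cj^2)^j}{(j!)^3}\int_{I''}H_{\alpha,0}\,dt
\]
for every $r_0>0$. Letting $j\to\infty$ gives $v=0$.
\end{proof}

\section{Modulation estimates}

Let $\Lambda=\frac n2+r\partial_r$ and $\Psi=(\Psi_1,\Psi_2)=(-\Lambda W,iW)$. Fix a real $Z_1$ and an imaginary $Z_2$ in $C_c^\infty((1,2))$ with $\langle\Psi_j,Z_l\rangle=\delta_{jl}$, for the real inner product of $L^2(\R^d)$. Given $\lambda(t)$ and $\theta(t)$, we always write
\[
 Q=e^{i\theta}W_\lambda,\qquad g=u-Q,\qquad\eta=Dg,\qquad\gamma(t,y)=e^{-i\theta}g(t,\lambda y),\qquad\zeta=D\gamma .
\]
Note that $\gamma$ keeps the amplitude of $g$. The intrinsic time $s$ is defined by $ds=\lambda^{-2}dt$. We say that $u$ \emph{has a $\delta$-core} on an interval if there are $C^1$ functions $\lambda,\theta$ on it such that
\begin{equation}\label{dcore}
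 \langle\gamma,Z_1\rangle=\langle\gamma,Z_2\rangle=0,\qquad\sup_{1\le y\le2}\lambda^{n/2}|\gamma|+|\lambda\lambda_t|+\lambda^2|\theta_t|\le\delta .
\end{equation}

\begin{lemma}\label{mod}
Let $u$ be bounded in $\dot H^1$ and satisfy \eqref{core}. There are $\lambda,\theta$ with $\lambda/\lambda_*\to1$ and $e^{i(\theta-\theta_*)}\to1$ such that, for every $\delta>0$, they define a $\delta$-core near $T_+$. Moreover, $\sup_{r\le A\lambda(t)}r^{n/2}|g(t,r)|\to0$ for every $A$.
\end{lemma}
\begin{proof}
For $t$ near $T_+$ the implicit function theorem gives a unique pair $(\log\lambda,e^{i\theta})$ in a small fixed neighbourhood of $(\log\lambda_*,e^{i\theta_*})$ which satisfies the orthogonality conditions. The distance between the two pairs tends to zero. The last assertion then follows from \eqref{radial}.

The integral $\int_{|x|<a\lambda_*(t)}|u(t)|^{2d/n}dx$ converges to a strictly increasing function of $a$, and $u$ is continuous in $\dot H^1$. So the local oscillation of $\log\lambda_*$, and then that of $e^{i\theta_*}$, tends to zero as $t\to T_+$. By uniqueness, $(\lambda,e^{i\theta})$ is continuous. It is $C^1$ because $u_t$ is continuous in $\dot H^{-1}$.

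Put $\tilde g=\lambda^{n/2}\gamma$ and $\beta=(\lambda\lambda_t,\lambda^2\theta_t)$. Then
\begin{equation}\label{geq}
 \tilde g_s=i\big(\Delta_d\tilde g+f(W+\tilde g)-f(W)\big)-\beta\cdot\Psi+\beta_1\Lambda\tilde g-i\beta_2\tilde g .
\end{equation}
Pairing with $Z_j$ and moving all derivatives onto $Z_j$ gives $|\beta|\lesssim\sup_{[1,2]}|\tilde g|\to0$.
\end{proof}

\paragraph{Local norms} We measure $\zeta$ in a space $X$ and source terms in a space $Y$:
\begin{align*}
 n=1:&\quad\|\zeta\|_X=\|\jp y^{-3/2}\zeta\|_{L^\infty},\ \ \zeta\in C[0,\infty);&&\|F\|_Y=\|\jp y^{5/4}F\|_{L^1};\\
 n=2:&\quad\|\zeta\|_X=\|\jp y^{-2}\zeta\|_{L^2};&&\|F\|_Y=\|\jp y^2F\|_{L^2}.
\end{align*}
In both cases $X$ contains the constants, $D^{-1}$ is bounded on $X$, and $Y\subset L^1$. Multiplication by $\jp y^{-4}$ maps $X$ to $Y$, and $D\Psi_j=O(\jp y^{-n-2})$ lies in $Y$. We set
\[
 N(t)=\|\zeta(t)\|_X .
\]
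For $\zeta\in X$ and $\gamma=D^{-1}\zeta$ define
\[
 b_j(\gamma)=\big\langle i(\Delta_d\gamma+f'(W)\gamma)+\gamma,Z_j\big\rangle,\qquad
 \cV\zeta=D\big(f'(W)\gamma+i\,b(\gamma)\cdot\Psi\big),\qquad\Pi\zeta=\int\cV\zeta\,dm .
\]
The operator $\cV:X\to Y$ is bounded and real linear. The term $\langle\gamma,Z_j\rangle$ in $b_j$ vanishes under \eqref{dcore}. It is included to remove the symmetry modes from the linear problem.

\begin{lemma}\label{split}
Let $0<\delta\le\varepsilon\ll1$ and let $u$ have a $\delta$-core. Then $i\eta_t+\Delta_n\eta+F+R=0$, where
\begin{gather*}
 F(t,r)=\lambda^{-2}e^{i\theta}(\cV\zeta+\varrho)(t,r/\lambda),\qquad\|\varrho\|_Y\lesssim\varepsilon N,\qquad\|F\|_{L^2}\lesssim\lambda^{-2}\|\eta\|_{L^2},\\
 |R|\lesssim_\varepsilon|g|^{4/n}(|g|+|\eta|).
\end{gather*}
Moreover, $\lambda^{1-n/2}|\lambda_t|\lesssim N$.
\end{lemma}
\begin{proof}
Pairing \eqref{geq} with $Z_j$ gives $\lambda^{-n/2}\beta=b(\gamma)+O(\delta N)$, which implies the last assertion. It also gives $|\beta|\lesssim\|\eta\|_{L^2}$. Now apply $D$ to
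\[
 ig_t+\Delta_dg+f'(Q)g+iQ_t+\mathcal N=0,\qquad\mathcal N=f(Q+g)-f(Q)-f'(Q)g,
\]
where $Q_t=\lambda^{-2-n/2}e^{i\theta}(\beta\cdot\Psi)(r/\lambda)$. Since $f$ is a polynomial in $u,\bar u$ and $|rQ_r|\lesssim|Q|$, we have
\[
 |D\mathcal N|\lesssim\big(|Q|^{4/n-1}|g|+|g|^{4/n}\big)(|g|+|\eta|).
\]
Let $R=\one_{|g|>\varepsilon|Q|}D\mathcal N$. The rest of $D\mathcal N$ is $O(\varepsilon|Q|^{4/n}(|g|+|\eta|))$. We put it into $\varrho$, together with the error in $\beta$. The stated bounds follow because $W^{4/n}\simeq\jp y^{-4}$.
\end{proof}

\section{Linearized equation}

We consider time-harmonic functions
\begin{equation}\label{harm}
 \zeta(s)=e^{-i\omega s}\zeta_++e^{i\omega s}\zeta_-,\qquad\omega\ge0,\quad\zeta_\pm\in X,
\end{equation}
with $\zeta_-=0$ if $\omega=0$. Since $\cV$ is only real linear, we regard $X$ as a real space and complexify it whenever we take Fourier transforms in $s$. For a real linear kernel $\cK$, a nonzero vector fixed by $\hat\cK(\pm\omega)$ then gives a nonzero solution of $\zeta=\cK*\zeta$ of the form \eqref{harm}.

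\begin{lemma}\label{liouville}
Let $\zeta$ be as in \eqref{harm}, with $\zeta_\pm\in H^2_{\rm loc}(\R^n)$, and let $i\zeta_s+\Delta_n\zeta+\cV\zeta=0$. Then $\zeta=0$ in each of the following cases:
\begin{itemize}
\item[(a)] $\omega=0$ and $\Pi\zeta=0$;
\item[(b)] $\omega=\kappa^2$ with $\kappa>0$, $\zeta_-$ is bounded, and $\zeta_+=y^{(1-n)/2}(ce^{i\kappa y}+o(1))$ as $y\to\infty$ for some $c\in\mathbb C$.
\end{itemize}
\end{lemma}
\begin{proof}
The functions $\gamma=D^{-1}\zeta$ and $y\gamma_y$ are bounded near $0$, and
\[
 \gamma_s=i(\Delta_d\gamma+f'(W)\gamma)-b(\gamma)\cdot\Psi .
\]
Hence $\partial_s\langle\gamma,Z_j\rangle=-\langle\gamma,Z_j\rangle$. Since $\gamma$ is periodic, $\langle\gamma,Z_j\rangle=0$. It therefore suffices to show that $\gamma(s)$ is a real combination of $\Psi_1$ and $\Psi_2$.

(a) We have $\Pi\zeta=\lim_{y\to\infty}y^n(f'(W)\gamma+ib\cdot\Psi)=iW(0)(\frac n2b_1+ib_2)$. So $b=0$ and $\Delta_d\gamma+f'(W)\gamma=0$. The real and imaginary parts of $\gamma$ solve second order equations whose solutions bounded at $0$ are the multiples of $\Lambda W$ and of $W$, respectively.

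(b) Let $B(s)$ be the primitive of $b(\gamma(s))$ with mean zero, and write $\gamma+B\cdot\Psi=e^{-i\omega s}G_++e^{i\omega s}\overline{G_-}$. We must show that $G_\pm=0$. With $U=W^{4/n}$ and $p=1+4/n$,
\[
 (\Delta_d\pm\kappa^2)G_\pm+U\big(\tfrac{p+1}2G_\pm+\tfrac{p-1}2G_\mp\big)=0 .
\]
For $y^{(d-1)/2}(G_+,G_-)$ this is a constant coefficient system with an $O(y^{-2})$ perturbation. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} it has a basis of solutions asymptotic, with their derivatives, to $e^{\pm i\kappa y}(1,0)$ and $e^{\pm\kappa y}(0,1)$. Our hypotheses exclude $e^{\kappa y}$ and $e^{-i\kappa y}$. The flux $y^{d-1}\mathrm{Im}(\overline{G_+}G_+'+\overline{G_-}G_-')$ is constant and vanishes at $0$, which excludes $e^{i\kappa y}$.

Suppose that $(G_+,G_-)\ne0$. After multiplication by a constant, $\phi=G_-+G_+$ and $\psi=G_--G_+$ are real, exponentially decaying, and positive for large $y$. They satisfy
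\[
 (\Delta_d+pU)\phi=\kappa^2\psi,\qquad(\Delta_d+U)\psi=\kappa^2\phi .
\]
For $y_0\ge0$ let $P$ solve $(\Delta_d+pU)P=W$ with $P(y_0)=P'(y_0)=0$. We claim that $P>0$ for $y>y_0$. Put $y=\tan(\vartheta/2)$ and $P=Wz$. Then
\[
 z_{\vartheta\vartheta}+(d-1)\cot\vartheta\,z_\vartheta+d\,z=w,\qquad w=\tfrac14(1+y^2)^2 .
\]
Differentiating gives $\big(\sin^{d+1}\vartheta\,(z_\vartheta/\sin\vartheta)_\vartheta\big)_\vartheta=\sin^d\vartheta\,w_\vartheta>0$. Both $z_\vartheta/\sin\vartheta$ and $\sin^{d+1}\vartheta\,(z_\vartheta/\sin\vartheta)_\vartheta$ are nonnegative at the initial point. Hence $z_\vartheta>0$ after it, which proves the claim.

Integration by parts now yields
\begin{equation}\label{flux}
 -y^{d-1}W^2(\psi/W)'\Big|_{y=y_0}=\kappa^2\int_{y_0}^\infty W\phi\,y^{d-1}dy=\kappa^4\int_{y_0}^\infty P\psi\,y^{d-1}dy .
\end{equation}
Thus $\psi/W$ decreases on every half-line $(y_0,\infty)$ on which $\psi>0$. It follows that $\psi$ has no largest zero, so $\psi>0$ on $(0,\infty)$. But then for $y_0=0$ the right side of \eqref{flux} is positive and the left side is zero.
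\end{proof}

\section{Bubble interaction}

Let $u$ have a $\delta$-core on $I=[t_0,t_1]$. Using Lemma \ref{split}, we write
\[
 \eta=h+e,\qquad h=S(t-t_0)\eta(t_0)+\cI R,\qquad e=\cI F,\qquad H(t)=\|h(t)\|_{L^\infty}.
\]
Here $h$ is the surrounding field, which includes all larger bubbles, and $e$ is the wave emitted by the core. Outside $I$ we extend $\lambda,\theta$ as constants and all other functions by zero.

Fix $q\in\{2,4\}$. For a function $\varphi(t,r)$ put $\varphi^\sharp(s,y)=\lambda^{2/q}e^{-i\theta}\varphi(t,\lambda y)\one_I(t)$. In this section $\|\cdot\|$ denotes the norm of $L^q(\R,ds;X)$, and $\xi=\eta^\sharp$. Since $dt=\lambda^2ds$,
\[
 \|\xi\|=\|N\|_{L^q(I)}<\infty\quad(q\le4/n),\qquad\|h^\sharp\|\lesssim\|H\|_{L^q(I)} .
\]

\paragraph{Freezing the parameters} For $t'<t$ write $\tau=t-t'$, $\sigma=s(t)-s(t')$, $\lambda=\lambda(t)$ and $\lambda'=\lambda(t')$. Let $L\ge10$ and $\delta L\ll1$. By \eqref{dcore},
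\begin{equation}\label{freeze}
\begin{aligned}
 &\lambda'/\lambda,\ \ e^{i(\theta(t')-\theta(t))},\ \ \tau/(\sigma\lambda^2)\ \text{ are all }1+O(\delta L)&&\text{if }\sigma\le L,\\
 &\tau\ge\tfrac L2\max(\lambda^2,\lambda'^2)&&\text{if }\sigma>L .
\end{aligned}
\end{equation}
Next, consider a sequence of $\delta_k$-cores on subintervals of $[0,T]$, with $\delta_k\to0$ and $\sup\lambda_k\to0$. For a fixed $C^1$ function $\varphi(t)$, the functions $a_k=\varphi^\sharp$, formed with $q=2$, satisfy
\begin{equation}\label{slow}
 \|a_k(\cdot-\sigma)-a_k\|\to0\quad\text{locally uniformly in }\sigma .
\end{equation}
Indeed, $|\partial_sa_k|\lesssim_\varphi(\delta_k+\lambda_k^2)\lambda_k$ inside the interval, and the two jumps of $a_k$ tend to zero.

\subsection{Dimension three}

Here $S$ is the Neumann propagator on the half-line. Let $S_D$ be the Dirichlet propagator, with kernel $E_\tau(r-\rho)-E_\tau(r+\rho)$. Let $\varphi\in L^2$ have bounded variation and put $\Phi(\tau)=S_D(\tau)\varphi$. Then $|\Phi_\rho|\lesssim\tau^{-1/2}\mathrm{Var}\,\varphi$. For $\psi\in L^1\cap L^2$, Green's formula gives
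\[
 \int\varphi\,S(\tau)\psi=\int\Phi(\tau)\psi+i\int_0^\tau(S(\tau')\psi)(0)\,\Phi_\rho(\tau-\tau',0)\,d\tau' .
\]
This holds first for test functions, and then in general by the two dispersive bounds. By superposition,
\begin{equation}\label{green}
 \int\varphi\,e(t)=i\int_{-\infty}^t\Big[\int\Phi(t-t',\rho)F(t',\rho)d\rho+\Phi_\rho(t-t',0)e(t',0)\Big]dt' .
\end{equation}
The inputs of this formula obey a bound which does not involve $\lambda$:
\begin{equation}\label{input}
 \int\rho|F(t,\rho)|d\rho+|e(t,0)|\lesssim N(t)+H(t).
\end{equation}
For $\varphi=r^{-1}\one_{[0,r]}$ we have $|\Phi(\tau,\rho)|\lesssim\rho\min(r^{-1}\tau^{-1/2},r\tau^{-3/2})$. The minimum is decreasing in $\tau$, and its integral is independent of $r$. Hence
\begin{equation}\label{sup}
 \|g(t)\|_{L^\infty}\lesssim H(t)+\cM(N+H)(t).
\end{equation}

Let $\Gamma(\tau_1,\tau_2;r,\rho)$ be the kernel of $S(\tau_1)S_D(\tau_2)$, and let $\tau=\tau_1+\tau_2$. Completing the square gives $\Gamma=\sum_\pm[\Theta(\pm r,\rho)-\Theta(\pm r,-\rho)]$, where
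\[
 \Theta(r,\rho)=\frac{E_\tau(r-\rho)}{\sqrt{\pi i}}\int_{-z}^\infty e^{ix^2}dx,\qquad z=\frac{\tau_2r+\tau_1\rho}{\sqrt{4\tau_1\tau_2\tau}} .
\]
The Fresnel integral is bounded and Lipschitz in $z$. Therefore
\begin{equation}\label{gamma}
 \rho^{-1}|\Gamma|+|\Gamma_\rho(\tau_1,\tau_2;r,0)|\lesssim r\tau^{-3/2}+\tau_1^{1/2}\tau_2^{-1/2}\tau^{-1}.
\end{equation}
Define $t_*=t-\tau_1$ by $s(t_*)=s(t)-1$. We use Duhamel's formula on $[t_*,t]$, and \eqref{green} at time $t_*$ with $\varphi=S(\tau_1)\psi$ for test functions $\psi$. This gives
\begin{equation}\label{mixed}
\begin{aligned}
 e(t)={}&i\int_{t_*}^tS(t-t')F(t')dt'\\
 &+i\int_{-\infty}^{t_*}\Big[\int\Gamma(\tau_1,t_*-t';\cdot,\rho)F(t',\rho)d\rho+\Gamma_\rho(\tau_1,t_*-t';\cdot,0)e(t',0)\Big]dt'.
\end{aligned}
\end{equation}
The frozen kernels vanish for $\sigma<0$. For $\sigma>0$ they are
\begin{gather*}
 \cA(\sigma)=iS(\sigma)\one_{\sigma<1}+iS(1)S_D(\sigma-1)\one_{\sigma>1},\qquad
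 \cB(\sigma)=i\Gamma_\rho(1,\sigma-1;\cdot,0)\one_{\sigma>1},\\
 \cK(\sigma)\zeta=\cA(\sigma)\cV\zeta+\cB(\sigma)\zeta(0).
\end{gather*}
The kernel of $\cA(\sigma)$ is continuous and is $O_\sigma(\jp r\jp\rho)$. Thus $\cA(\sigma):Y\to X$ is compact, and it is norm continuous for $\sigma\ne0,1$. By \eqref{gamma}, the norms of $\cA,\cB,\cK$ are $O(\sigma^{-1/2}+|\sigma-1|^{-1/2})$ for $\sigma\le2$ and $O(\sigma^{-3/2})$ for $\sigma\ge2$.

\begin{lemma}\label{invert}
The operator $1-\cK*$ is invertible on $L^q(\R;X)$, and $\int\cB\,d\sigma$ is the constant function $1$.
\end{lemma}
\begin{proof}
Let $F\in Y\cap L^2$, $c\in\mathbb C$, $\mathrm{Im}\,\omega>0$, and $\kappa=\sqrt\omega$ with $\mathrm{Im}\,\kappa>0$. The function
\[
 \phi(y)=ce^{i\kappa y}+\int_0^\infty\frac{\sin(\kappa\min(y,\rho))}\kappa e^{i\kappa\max(y,\rho)}F(\rho)d\rho
\]
solves $\phi''+\omega\phi+F=0$ with $\phi(0)=c$. Repeat the derivation of \eqref{mixed} for $e^{-i\omega s}\phi$, which decays as $s\to-\infty$. The only change is a boundary term on the Neumann interval, and we obtain
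\begin{equation}\label{symbol}
 \hat\cA(\omega)F+\hat\cB(\omega)c=\phi+i\phi'(0)\int_0^1K(\sigma,\cdot,0)e^{i\omega\sigma}d\sigma .
\end{equation}
By continuity this holds for real $\omega$ too. The case $F=0$, $\omega=0$ gives $\int\cB=1$.

Suppose that $\zeta=\cK*\zeta$ has the form \eqref{harm}, and write $\cV\zeta=e^{-i\omega s}F_++e^{i\omega s}F_-$. Apply \eqref{symbol} at the frequencies $\pm\omega$, with $F=F_\pm$ and $c=\zeta_\pm(0)$. Evaluating at $y=0$ gives
\[
 \phi_\pm'(0)\int_0^1\sigma^{-1/2}e^{\pm i\omega\sigma}d\sigma=0 .
\]
The integral is not zero: for $\omega>0$ its imaginary part is nonzero because $\sigma^{-1/2}$ is strictly decreasing. Thus $\zeta_\pm=\phi_\pm$ and $\phi_\pm'(0)=0$. If $\omega=0$, the last identity says that $\Pi\zeta=0$. In all cases Lemma \ref{liouville} gives $\zeta=0$. Since $\hat\cK(\omega)$ is compact, Lemma \ref{wiener} applies.
\end{proof}

\begin{proposition}\label{screen3}
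Let $d=3$. There are absolute constants $\varepsilon$ and $\delta_0$ such that the following holds, with this $\varepsilon$ in Lemma \ref{split}.
\begin{itemize}
\item[(a)] If $u$ has a $\delta_0$-core on $I$, then $\|N\|_{L^4}+\|g\|_{L^4L^\infty}\lesssim\|\eta\|_{L^\infty L^2}+\|R\|_{L^{4/3}L^1}$.
\item[(b)] Let $u_k$ have $\delta_k$-cores on $[0,T]$, with $\delta_k\to0$ and $\sup\lambda_k\to0$. If the right side in (a) is bounded in $k$, then $\|N_k\|_{L^2}\to0$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $I_L=\{t\in I:s(t_1)-s(t)\le L\}$. We claim that, on the whole $s$-axis,
\begin{gather}
 \xi-\cK*\xi=\one_I\big(h^\sharp-\cB*h^\sharp(\cdot,0)\big)+\err,\label{conv3}\\
 \|\err\|\lesssim\varepsilon\|\xi\|+\big(L^{-1/2}+o_L(1)\big)\big(\|\xi\|+\|H\|_{L^q}\big)+\|N\|_{L^q(I_L)},\nonumber
\end{gather}
where $o_L(1)\to0$ as $\delta\to0$ for fixed $L$. On $I$ we apply \eqref{mixed} to $e^\sharp=\xi-h^\sharp$, and split the integral at $\sigma=L$.

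For $\sigma\le L$ we rescale by $\lambda'$. By homogeneity and \eqref{freeze}, the resulting kernels are those of $\cA$ and $\cB$, except that their values, their time arguments and the variable $y$ are multiplied by factors $1+O(\delta L)$. For fixed $\sigma\ne1$ they converge in norm as $\delta\to0$, uniformly in $s$. They are dominated by $C(\sigma^{-1/2}+|\sigma-1|^{-1/2})$. Dominated convergence and Young's inequality give the $o_L(1)$ term. The source $\varrho$ contributes $O(\varepsilon\|\xi\|)$.

For $\sigma>L$ we use \eqref{freeze}, \eqref{input} and \eqref{gamma}. The contribution to $\|e(t,\lambda\cdot)\|_X$ is at most
\[
 C\int_{L\lambda^2/2}^\infty\lambda\tau^{-3/2}(N+H)(t-\tau)d\tau\lesssim L^{-1/2}\cM(N+H)(t),
\]
and the maximal theorem applies. The frozen kernels have $L^1$ norm $O(L^{-1/2})$ on $\sigma>L$.

Before $I$ both sides of \eqref{conv3} vanish. After $I$ we have $\err=-\cK*\xi$, whose norm there is $O(L^{-1/2}\|\xi\|+\|N\|_{L^q(I_L)})$. This proves the claim. By Lemma \ref{invert}, the multiples of $\|\xi\|$ can be absorbed if we choose $\varepsilon$ small, $L$ large, and then $\delta_0$ small.

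(a) Take $q=4$. Estimate \eqref{str1} bounds $\|H\|_{L^4}$. Applied on $I_L$, it also bounds $\|N\|_{L^4(I_L)}$, since $\|F\|_{L^1(I_L;L^2)}\lesssim L\|\eta\|_{L^\infty L^2}$. This gives the bound on $N$, and \eqref{sup} gives the bound on $g$.

(b) Take $q=2$. For fixed $L$ we have $|I_L|\to0$, so $\|N_k\|_{L^2(I_L)}\to0$ by (a). Letting $k\to\infty$ and then $L\to\infty$, we get
\[
 \limsup\|\xi_k\|\lesssim\limsup\|h_k^\sharp-\cB*h_k^\sharp(\cdot,0)\| .
\]
By Lemma \ref{compact} we may assume that $h_k$ converges in $L^2([0,T];C[0,1])$. Choose a smooth $\varphi(t,r)$ within distance $\alpha$ of the limit, and let $a_k=\varphi(\cdot,0)^\sharp$. Then $\limsup\|h_k^\sharp-a_k\|\lesssim\alpha$, because the weight of $X$ is at most $\lambda_k^{3/2}$ where $\lambda_ky>1$. Finally, $\|a_k-\cB*a_k\|\to0$ by \eqref{slow} and $\int\cB=1$. Since $\alpha>0$ is arbitrary, $\|\xi_k\|\to0$.
\end{proof}

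\subsection{Dimension four}

Now $X$ is a Hilbert space and $q=2$. Let $h_0=S(t)DW$. This function and its derivatives are bounded, because $DW\in H^\infty(\R^2)$.

\begin{proposition}\label{screen4}
Let $d=4$. For every $\alpha>0$ there are $\varepsilon>0$ and $C_\alpha$ such that the following holds, with this $\varepsilon$ in Lemma \ref{split}. Let $u_k$ have $\delta_k$-cores on $I_k=[0,T_k]\subset[0,T]$, with $\delta_k\to0$ and $\sup_{I_k}\lambda_k(1+N_k)\to0$. Then
\[
 \limsup_k\|N_k\|_{L^2(I_k)}\le\alpha T^{1/2}+C_\alpha\limsup_k\|h_k-h_0\|_{L^2(I_k;L^\infty)} .
\]
\end{proposition}
\begin{proof}
We drop the index $k$, and put $x=\|\xi\|$ and $z=\|h-h_0\|_{L^2L^\infty}$. We may assume that $z$ is bounded. The symbol $o$ denotes $(1+x)$ times a sequence tending to zero. Let $a=h_0(\cdot,0)^\sharp$. Since $|h_0(t,r)-h_0(t,0)|\lesssim r^{1/2}$, we have $\|h^\sharp-a\|\lesssim z+o$. Also $\|a\|\lesssim T^{1/2}$.

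\emph{Step 1: the long memory term.} For a constant $A\ge1$ define
\[
 \mathfrak m(t)=\int F(t)\,dm,\qquad c(t)=\frac12\int_{-\infty}^t\frac{\mathfrak m(t')\,dt'}{t-t'+A(\lambda^2+\lambda'^2)},\qquad
 \cK_A(\sigma)\zeta=iS(\sigma)\cV\zeta-\frac{\Pi\zeta}{2(\sigma+2A)},
\]
with $\cK_A=0$ for $\sigma<0$. Note that $|\mathfrak m|\lesssim N$. The formula for $K$ gives $|K(\tau,r,\rho)|\lesssim\tau^{-3/4}(r\rho)^{-1/4}$ and
\[
 \Big|iK(\tau,\lambda y,\lambda'y')-\frac1{2(\tau+A(\lambda^2+\lambda'^2))}\Big|\lesssim_A\frac{\lambda^{1/2}+\lambda'^{1/2}}{\tau^{5/4}}\jp y^{1/2}\jp{y'}^{1/2}.
\]
Both $(yy')^{-1/4}$ and $\jp y^{1/2}\jp{y'}^{1/2}$ are Hilbert--Schmidt kernels from $Y$ to $X$. Thus $\cK_A(\sigma)$ is compact and norm continuous for $\sigma>0$, with norm $O_A(\min(\sigma^{-3/4},\sigma^{-5/4}))$.

We freeze the parameters in Duhamel's formula for $e-c$, as in the proof of \eqref{conv3}. The part $\sigma\le L$ is again handled by dominated convergence. The part $\sigma>L$ contributes at most
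\[
 C_A\int_{\tau\ge\frac L2\max(\lambda^2,\lambda'^2)}(\lambda^{1/2}+\lambda'^{1/2})\tau^{-5/4}N(t')dt'
\]
to $\|e(t,\lambda\cdot)-c(t)\|_X$. The term with $\lambda^{1/2}$ is $O_A(L^{-1/4}\cM N(t))$. The term with $\lambda'^{1/2}$ is the adjoint of an operator with the same bound. So both are $O_A(L^{-1/4}x)$ in $L^2(dt)$. After the end of $I_k$, the norm of $\cK_A*\xi$ is $O_A(L^{-1/4}x+L^{1/2}\sup\lambda N)$. Letting $L\to\infty$ slowly with $k$, we obtain on the whole axis
\begin{equation}\label{conv4}
 \xi-\cK_A*\xi=v+\err,\qquad v=c^\sharp+a,\qquad\|\err\|\le Cz+C_A\varepsilon x+o .
\end{equation}
The function $v$ does not depend on $y$. It follows from \eqref{conv4} that $\|c^\sharp\|\le C_Ax+C(T^{1/2}+z)+o$.

\emph{Step 2: positivity and slow variation.} The kernel
\[
 \frac1{|t-t'|+A(\lambda^2+\lambda'^2)}=\int_0^\infty e^{-\nu A\lambda^2}e^{-\nu|t-t'|}e^{-\nu A\lambda'^2}d\nu
\]
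is positive definite for every function $\lambda(t)$. Hence $\mathrm{Re}\int c^\sharp\overline{\mathfrak m^\sharp}ds=\mathrm{Re}\int c\,\overline{\mathfrak m}\,dt\ge0$. Since $\|\mathfrak m^\sharp-\Pi\xi\|\lesssim\varepsilon x$, we deduce
\begin{equation}\label{pos}
 -\mathrm{Re}\int v\,\overline{\Pi\xi}\,ds\lesssim x\big(T^{1/2}+z+C_A\varepsilon x+o\big).
\end{equation}
By Cauchy--Schwarz, $|c^\sharp|\lesssim A^{-1/2}x$ pointwise, which bounds the jumps of $c^\sharp$. When $A\delta\le1$, differentiation gives $\lambda^2|c_t|\lesssim A^{-1}(N+\cM N)$. So the $L^2$ norm of $\partial_sc^\sharp$ inside $I_k$ is at most $CA^{-1}x+o$. Together with \eqref{slow}, this gives $\|v(\cdot-\sigma)-v\|\lesssim A^{-1/2}x+o$ for $|\sigma|\le1$. By Plancherel's theorem, for $0<\omega_0\le1$,
\begin{equation}\label{high}
 \|\hat v\|_{L^2(|\omega|>\omega_0)}\lesssim\omega_0^{-1}(A^{-1/2}x+o).
\end{equation}
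We collect the errors in $\cE=z+(C_A\varepsilon+\omega_0^{-1}A^{-1/2})x+o$.

\emph{Step 3: frequencies $|\omega|>\omega_0$.} For $\omega\ne0$ let $\hat\cK_\infty(\omega)$ be the Fourier transform of $\one_{\sigma>0}\,iS(\sigma)\cV$, taken as an improper integral. Then $\hat\cK_A(\omega)-\hat\cK_\infty(\omega)=O((A|\omega|)^{-1})$ in operator norm. The operator $\hat\cK_\infty(\omega)$ is compact, is continuous in $\omega$, and tends to zero as $|\omega|\to\infty$.

A vector fixed by it gives a function \eqref{harm} with $\zeta_\pm=(-\Delta_2\mp\omega-i0)^{-1}F_\pm$, where $F_\pm\in Y$ are the components of $\cV\zeta$. Here $\zeta_-\in H^2(\R^2)$ is bounded. The outgoing resolvent has kernel $\frac{i\pi}2J_0(\kappa\min(y,\rho))H_0^{(1)}(\kappa\max(y,\rho))$, so $\zeta_+$ has the asymptotics in Lemma \ref{liouville}(b). Thus $\zeta=0$. Consequently, for $A$ large depending on $\omega_0$, the operators $1-\hat\cK_A(\omega)$ have inverses bounded by $C(\omega_0)$ on $|\omega|\ge\omega_0$. By \eqref{conv4} and \eqref{high},
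\begin{equation}\label{xihigh}
 \|\hat\xi\|_{L^2(|\omega|>\omega_0;X)}\le C(\omega_0)\cE .
\end{equation}

\emph{Step 4: frequencies $|\omega|\le\omega_0$.} Suppose that $\Pi\zeta=0$ and that $\zeta-\hat\cK_1(0)\zeta$ is a constant $w$. Since $\hat\cK_1(0)\zeta=\lim_{\nu\downarrow0}(-\Delta_2-i\nu)^{-1}\cV\zeta$ in $X$, we get $\Delta_2\zeta+\cV\zeta=0$. Lemma \ref{liouville}(a) gives $\zeta=0$, and so $w=0$. By compactness and continuity, for all small $|\omega|$, all $\zeta$ and all constants $w$,
\begin{equation}\label{static}
 \|\zeta\|_X+|w|\lesssim\|\zeta-\hat\cK_1(\omega)\zeta-w\|_X+|\Pi\zeta| .
\end{equation}
We have $\cK_A=\cK_1+\ell_A\Pi$, where
\[
 \ell_A(\sigma)=\frac{\one_{\sigma>0}}2\Big(\frac1{\sigma+2}-\frac1{\sigma+2A}\Big),\qquad
 \mathrm{Re}\,\hat\ell_A(\omega)=\frac12\int_0^\infty\frac{\nu(e^{-2\nu}-e^{-2A\nu})}{\nu^2+\omega^2}d\nu .
\]
The last expression increases with $A$ and equals $\frac12\log A$ at $\omega=0$. Given $B\ge1$, we can therefore fix $\omega_0$ so that, for $|\omega|\le\omega_0$, estimate \eqref{static} holds and $\mathrm{Re}\,\hat\ell_A\ge B$ for all large $A$. On this range \eqref{conv4} and \eqref{static} give
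\begin{equation}\label{low}
 \|\hat\xi\|_X+|\hat v+\hat\ell_A\Pi\hat\xi|\lesssim|\Pi\hat\xi|+\|\widehat{\err}\|_X .
\end{equation}
Pair $\hat v+\hat\ell_A\Pi\hat\xi$ with $\Pi\hat\xi$ and integrate over $|\omega|\le\omega_0$. By Plancherel's theorem, \eqref{pos} and \eqref{high},
\[
 B\|\Pi\hat\xi\|^2_{L^2(|\omega|\le\omega_0)}\lesssim x(T^{1/2}+x+\cE).
\]
Combining this with \eqref{low} and \eqref{xihigh} yields $x^2\le CB^{-1}x(T^{1/2}+x+\cE)+C(\omega_0)\cE^2$. For large $B$ it follows that
\[
 x\le CB^{-1}T^{1/2}+C(\omega_0)\cE .
\]
Choose $B$ so that also $CB^{-1}\le\alpha/2$, which fixes $\omega_0$. Then choose $A$ large, and finally $\varepsilon$ small, so that the coefficient of $x$ in $C(\omega_0)\cE$ is at most $1/2$ for large $k$. The proposition follows.
\end{proof}

\section{Proof of main theorems}

\subsection{The surrounding field at the origin}

\begin{lemma}\label{trace}
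Let $u_k$ be bounded in $L^\infty([0,T];\dot H^1)$ and have $\delta_k$-cores, with $\delta_k\to0$ and $\sup\lambda_k\to0$. Assume that $\|g_k\|_{L^4L^\infty}$ is bounded if $d=3$, and that $\|\eta_k\|_{L^4L^4}$ is bounded if $d=4$. Then a subsequence of $g_k$ converges locally uniformly on $[0,T]\times(0,\infty)$ to a solution $u_\infty$ of (NLS), and
\[
 \Big|\int\phi(t)Du_\infty(t,0)dt\Big|\lesssim\|\phi\|_{L^\infty}\limsup_k\|N_k\|_{L^1},\qquad\phi\in C_c^\infty(0,T).
\]
\end{lemma}
\begin{proof}
The functions $\partial_tu_k$ are bounded in $\dot H^{-1}$, and $Q_k\to0$ away from the origin. So a subsequence of $u_k$ and of $g_k$ converges as stated, and weakly in $\dot H^1$ at each time. As $1+4/n<2d/n$, the limit solves (NLS) in distributions. It inherits the assumed bounds. If $d=4$, then $Df(u_\infty)\in L^{4/3}L^{4/3}$, and \eqref{str2} gives $Du_\infty\in L^2L^\infty$. In both dimensions we obtain $f(u_\infty)\in L^1\dot H^1$, so $u_\infty$ is a strong solution.

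Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For fixed $r_0>0$ we test
\[
 i\partial_tu_k+r^{-1}\partial_r\eta_k+f(u_k)-f(Q_k)=0
\]
against $\phi(t)\big(\chi(r/r_0)-\chi(r/\lambda_k(t))\big)r\,dr\,dt$, and integrate by parts. We use $|f(u)-f(Q)|\lesssim|Q|^{4/n}|g|+|g|^{1+4/n}$. Three terms are concentrated at the scale $\lambda=\lambda_k$. By Lemma \ref{split} and \eqref{dcore} they satisfy
\[
 \frac1\lambda\int_\lambda^{2\lambda}|\eta_k|dr+\frac{|\lambda_t|}\lambda\int_\lambda^{2\lambda}|u_k|r\,dr+\int_0^\infty|Q_k|^{4/n}|g_k|r\,dr\lesssim N_k .
\]
The term containing $\phi'$ is $O(r_0^{2-n/2})$. By H\"older's inequality, $\int_0^T\int_0^{2r_0}|g_k|^{1+4/n}r\,dr\,dt$ is $O(r_0^{3/2})$ if $d=3$ and $O(r_0^{1/2})$ if $d=4$. These bounds are uniform in $k$. The only remaining term is $-\iint\phi\,\eta_k\,r_0^{-1}\chi'(r/r_0)\,dr\,dt$. Letting $k\to\infty$ and then $r_0\to0$ turns it into $\int\phi\,Du_\infty(t,0)dt$.
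\end{proof}

Below we use the time reversal $u(t)\mapsto\overline{u(-t)}$, which preserves (NLS) and \eqref{dcore}. We also note that \eqref{res} and \eqref{scales}, with $J\ge1$, imply \eqref{core} with $(\lambda_*,\theta_*)=(\lambda_J,\theta_J)$. Indeed, $e^{it\Delta}u_+$ tends to zero in $L^{2d/n}(\R^d)$ if $T_+=\infty$, and converges in $\dot H^1$ otherwise.

\subsection{The three-dimensional case}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $\lambda,\theta$ from Lemma \ref{mod}. We consider only times so close to $T_+$ that they define a $\delta_0$-core. Let $M\ge1$ bound $\|\eta(t)\|_{L^2}$.

\emph{Step 1: a conditional bound.} Let $0<\mu\le\infty$, and suppose that $r^{1/2}|g|\le\varepsilon_0$ for $t\in I$ and $r<\mu$. Since $\int_0^\infty\min(G,\varepsilon_0r^{-1/2})^8dr\simeq\varepsilon_0^2G^6$,
\[
 \|R(t)\|_{L^1}\lesssim M\|g(t)\|_{L^8}^4\lesssim M\varepsilon_0\|g(t)\|_{L^\infty}^3+M^5\mu^{-3/2}.
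\]
By Proposition \ref{screen3}(a) and a continuity argument, there are $\varepsilon_0,T_0\in(0,1)$, depending only on $M$, such that
\begin{equation}\label{apriori}
 \|g\|_{L^4(I;L^\infty)}+\|R\|_{L^{4/3}(I;L^1)}\lesssim M\qquad\text{whenever also }|I|\le T_0\mu^2 .
\end{equation}

\emph{Step 2: no second concentration.} For $0<\varepsilon_1\le\varepsilon_0$ let
\[
 \mu(t)=\inf\{r>0:r^{1/2}|g(t,r)|\ge\varepsilon_1\}\in(0,\infty].
\]
This function is bounded below on compact intervals, and $\lambda/\mu\to0$ by Lemma \ref{mod}. We claim that $\mu(t)=\infty$ for all large $t$ if $T_+=\infty$, and that $\liminf_{t\to T_+}\mu(t)>0$ if $T_+<\infty$.

Otherwise there are $t_k\to T_+$ with $\mu(t_k)<\infty$, and with $\mu(t_k)\to0$ if $T_+<\infty$. Let $I_k$ be the interval of length $\mu(t_k)^2$ which starts at $t_k$ if $T_+=\infty$, and ends at $t_k$ if $T_+<\infty$. We may assume that $\mu\ge\mu(t_k)/2$ on $I_k$. Indeed, if this fails at some point of $I_k$, move $t_k$ there and repeat. The total displacement is at most $\frac43\mu(t_k)^2$, so the process stays in a compact interval and must stop.

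Translate $t_k$ to $0$, rescale $\mu(t_k)$ to $1$, and reverse time if $T_+<\infty$. We obtain solutions $u_k$ with $\delta_k$-cores on $[0,1]$, where $\delta_k\to0$ and $\lambda_k^2\le\lambda_k(0)^2+2\delta_k\to0$. Moreover,
\[
 |g_k(0,1)|=\varepsilon_1,\qquad r^{1/2}|g_k(t,r)|\le\varepsilon_1\quad\text{for }r\le\tfrac12 .
\]
By \eqref{apriori}, Proposition \ref{screen3}(b) and Lemma \ref{trace} apply on $[0,T_0/4]$. The limit is a solution with $|u_\infty(0,1)|=\varepsilon_1$ and $Du_\infty(t,0)=0$ for almost every $t$. This contradicts Lemma \ref{uc} and proves the claim.

\emph{Step 3: conclusion.} The claim with $\varepsilon_1=\varepsilon_0$ and \eqref{apriori} give $g\in L^4([t_0,T_+);L^\infty)$ for some $t_0$. Since $g$ is bounded in $L^6(\R^3)$, we get $g\in L^{10}([t_0,T_+)\times\R^3)$.

If $T_+=\infty$, the claim for all $\varepsilon_1$ says that $\|r^{1/2}g(t)\|_{L^\infty}\to0$. Now let $T_+<\infty$. As $u_t$ is bounded in $\dot H^{-1}$, interpolation gives $u(t)-u(t')\to0$ in $L^2(\R^3)$ as $t,t'\to T_+$. By the radial Sobolev inequality, $r|u(t)-u(t')|\to0$ uniformly. Together with $\lambda\to0$ and the claim, this shows that $r^{1/2}g(t)$ is uniformly Cauchy. In both cases \eqref{radial} gives the convergence in $L^6(\R^3)$.
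\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $d=3$]
Suppose that $J\ge2$, and apply Theorem \ref{main3} to the smallest bubble. By \eqref{res},
\[
 \int_{|x|<\lambda_{J-1}(t)}|g(t)|^6dx\longrightarrow\int_{|x|<1}W^6dx>0 .
\]
This contradicts Theorem \ref{main3}. Indeed, $g(t)\to0$ in $L^6$ if $T_+=\infty$, while $g(t)$ converges in $L^6$ and $\lambda_{J-1}\to0$ if $T_+<\infty$.
\end{proof}

\subsection{The four-dimensional case}

\begin{proof}[Proof of Theorem \ref{main} for $d=4$]
Suppose that $J\ge2$, and apply Lemma \ref{mod} to the smallest bubble. Then $\lambda\to0$ if $T_+<\infty$. If $T_+=\infty$, then $\lambda=o(t^{1/2})$ because $\lambda\lambda_t\to0$. We first check that
\begin{equation}\label{locsmall}
 \lambda N=\|\jp{r/\lambda}^{-2}\eta\|_{L^2}\to0,\qquad t\to T_+ .
\end{equation}
The error in \eqref{res} and the change of parameters contribute $o(1)$, and the larger bubbles contribute $O(\lambda/\lambda_{J-1})$. If $Du_+$ is a test function, the radiation contributes $O(\lambda/(1+t))$. The general case follows by density.

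Take any $t_k\to T_+$. Translate, rescale and rotate so that $t_k$ becomes $0$ and the $(J-1)$-th bubble at this time becomes $W$. Reverse time if $T_+<\infty$. As before, we obtain solutions $u_k$ with $\delta_k$-cores on $[0,1]$, where $\delta_k\to0$ and $\sup\lambda_k\to0$. Since \eqref{locsmall} is scale invariant, also $\sup\lambda_kN_k\to0$. Furthermore, $g_k(0)\rightharpoonup W$ and
\begin{equation}\label{data}
 \|S(t)\eta_k(0)-h_0\|_{L^2([0,1];L^\infty)}\to0 .
\end{equation}
Indeed, $\|S(t)DW_\nu\|_{L^\infty}\lesssim\nu^{-1}$ disposes of the bubbles with $j<J-1$, and \eqref{str2} disposes of the error. The radiation contributes the $L^2L^\infty$ norm of the fixed function $S(t)Du_+$ on intervals which escape to infinity or shrink to a point. By interpolation with $L^\infty L^2$, \eqref{data} also holds in $L^4L^4$.

Fix a small $\alpha>0$, take $\varepsilon$ from Proposition \ref{screen4}, and let $T$ be small depending on $\alpha$. Let $T_k\le T$ be maximal with $\|\eta_k\|_{L^4([0,T_k];L^4)}\le T^{1/5}$. On $[0,T_k]$, Lemma \ref{split} gives $\|R_k\|_{L^{4/3}L^{4/3}}\lesssim_\alpha T^{3/5}$. By \eqref{str2} and \eqref{data},
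\[
 \limsup_k\|h_k-h_0\|_{L^2L^\infty\cap L^4L^4}\lesssim_\alpha T^{3/5}.
\]
Proposition \ref{screen4} now yields
\begin{equation}\label{final}
 \limsup_k\|N_k\|_{L^2(0,T_k)}\le\alpha T^{1/2}+C_\alpha T^{3/5}\le2\alpha T^{1/2}.
\end{equation}
Since $\|F_k\|_{L^2L^1}\lesssim\|N_k\|_{L^2}$, another use of \eqref{str2} gives
\[
 \limsup_k\|\eta_k\|_{L^4([0,T_k];L^4)}\le CT^{1/4}+C_\alpha T^{3/5}<T^{1/5}.
\]
Hence $T_k=T$ for large $k$, and Lemma \ref{trace} applies. The limit has initial value $W$, so $u_\infty\equiv W$ by uniqueness. Choose $0\le\phi\le1$ with $\int\phi\ge T/2$. Lemma \ref{trace} and \eqref{final} give
\[
 T\,W(0)\lesssim T^{1/2}\limsup_k\|N_k\|_{L^2(0,T)}\le2\alpha T,
\]
with an absolute implicit constant. This is a contradiction if $\alpha$ is small enough.
\end{proof}

\end{document}
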